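\documentclass[reqno,10pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Mov}{Mov}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
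\newcommand{\nn}{\mathfrak{n}}

\begin{document}

\title[Volumes of weak log Fano varieties]{Bounding the volumes of singular weak log Fano varieties in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n$ and $\epsilon>0$. We prove that in all sufficiently large characteristics the anti-canonical volumes of $n$-dimensional $\epsilon$-lc weak log Fano pairs are bounded, and that the optimal bound is the same as for complex Fano varieties. In the same range of characteristics we prove the Borisov--Alexeev--Borisov conjecture in every dimension. No resolution, lifting or Frobenius splitting is assumed to exist.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Unless another field is named, varieties are defined over an algebraically closed field $k$. Our notation follows \cite{KM}.

\begin{definition}
A \emph{pair} $(X,\Delta)$ consists of a normal projective variety $X$ and an effective $\mathbb{R}$-divisor $\Delta$ with $K_X+\Delta$ $\mathbb{R}$-Cartier. It is \emph{weak log Fano} if $-(K_X+\Delta)$ is nef and big. The variety $X$ is \emph{Fano} if $-K_X$ is $\mathbb{Q}$-Cartier and ample.
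\end{definition}

\begin{definition}
Let $0<\epsilon\leqslant1$. A pair $(X,\Delta)$ is \emph{$\epsilon$-lc} if the log discrepancy $a(E,X,\Delta)$ is at least $\epsilon$ for every prime divisor $E$ on every normal birational model of $X$.
\end{definition}

For $X$ of dimension $n$ put $\Vol(-K_X)=\limsup_m n!\,h^0(X,-mK_X)/m^n$. Let $\mathcal{V}(n,\epsilon)$ be the set of anti-canonical volumes of \emph{complex} $\epsilon$-lc Fano varieties of dimension $n$. It is finite by \cite[Theorem 1.1]{B2}, and we write $M(n,\epsilon)$ for its maximum. Our main result is the following.

\begin{thm}\label{main}
For every $n\geqslant 1$ and $0<\epsilon\leqslant 1$ there is an integer $p_0=p_0(n,\epsilon)$ with the following property. If $\operatorname{char}k>p_0$ and $(X,\Delta)$ is an $n$-dimensional $\epsilon$-lc weak log Fano pair over $k$, then
$$
(-(K_X+\Delta))^n\leqslant \Vol(-K_X)\leqslant M(n,\epsilon).
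$$
More precisely, $\Vol(-K_X)\in\mathcal{V}(n,\epsilon)$, and every element of $\mathcal{V}(n,\epsilon)$ is the volume of an $\epsilon$-lc Fano $n$-fold over $k$. In particular the bound is optimal over $k$.
\end{thm}

\begin{remark}
For $n=2$, C.~Jiang \cite[Theorem 1.3]{J} bounds $(K_X+\Delta)^2$ in every characteristic by
$$
M(2,\epsilon)=\max\Big\{9,\ \lfloor 2/\epsilon\rfloor+4+\frac{4}{\lfloor 2/\epsilon\rfloor}\Big\},
$$
and he describes the cases of equality. So the optimal bound for surfaces does not depend on the characteristic. Theorem \ref{main} extends this to all dimensions, outside finitely many characteristics.
\end{remark}

Over $\mathbb{C}$, Bie, Du and Yu \cite[Theorem 1.1]{BDY} prove that $M(n,\epsilon)\leqslant C_n\epsilon^{-(2^n-n-1)}$, where $C_n$ depends only on $n$. This gives the following consequence.

\begin{cor}\label{order}
In the situation of Theorem \ref{main},
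$$
(-(K_X+\Delta))^n\leqslant C_n\,\epsilon^{-(2^n-n-1)}.
$$
\end{cor}

Volume bounds are one part of the following conjecture.

\begin{conj}[Borisov--Alexeev--Borisov]\label{bab}
For fixed $n$ and $\epsilon$, the varieties $X$ underlying $n$-dimensional $\epsilon$-lc weak log Fano pairs form a bounded family.
\end{conj}

Alexeev \cite{A} proved the conjecture for surfaces. In characteristic zero, Birkar proved it in all dimensions \cite{B1,B2}, and the growth of the volume bound was determined by Jiang and Zou \cite{JZ} for threefolds and in \cite{BDY} in general. These higher-dimensional arguments use resolution of singularities, vanishing theorems and the minimal model program, none of which is available in general in positive characteristic. For threefolds in large characteristic the conjecture was recently proved by J.~Liu and by X.~Jiang; see \cite[Theorem 1.2]{XJ} and the attribution given there. We prove it in every dimension.

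\begin{thm}\label{bounded}
For every $n$ and $\epsilon$ there are integers $p_0$ and $b_0$ with the following property. If $\operatorname{char}k>p_0$ and $(X,\Delta)$ is an $n$-dimensional $\epsilon$-lc weak log Fano pair over $k$, then $X$ has a very ample divisor of degree at most $b_0$. Hence these varieties form a bounded family over $\Spec\mathbb{Z}$.
\end{thm}

We do not treat small characteristics. Our $p_0$ is not explicit and depends on $\epsilon$, whereas the threshold for threefolds in \cite{XJ} does not.

Both theorems are proved by studying a sequence of pairs whose characteristics tend to infinity. In Section \ref{s:I} we construct a rational fibration of $X$ with birationally bounded fibers, such that a suitable multiple of $-K_X$ is very positive in the normal directions. In Section \ref{s:II} we lift sections from a fiber by an iterated Frobenius trace. One iteration bounds the multiple, and a second shows that the base is a point. Sections \ref{s:III} and \ref{s:IV} compare $X$ with a variety of characteristic zero. Resolution of singularities and \cite{BCHM} are used only in characteristic zero.

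Several ideas come from earlier work. Differentiating sections of high multiplicity at a general point goes back to Ein, K\"uchle and Lazarsfeld \cite{EKL}. Hwang and Keum \cite{HwK} used this to construct fibrations, and our loci $Z_a(x)$ are modelled on those of Ambro and Ito \cite{AI}. We use Frobenius roots as in \cite{BMS}, and trace maps as in \cite{Sch,Pat}. Diophantine approximation is used for effective birationality in \cite{B3}. Proposition \ref{margin} is a form of the signed discrepancy estimates of Jiao \cite{Jiao} and of Bie, Du and Yu \cite{BDY}, which also rest on projections, clusters of roots and symmetric functions. We include a short proof of the form we need.

\section{Preliminaries}

\subsection{Anti-canonical forms}
Let $X$ be a normal projective variety of dimension $n$ and put $\omega=\bigwedge^n\Omega^1_{k(X)/k}$. We call an element $s\in\omega^{\otimes(-m)}$ a \emph{form of level $m$}. It is a rational section of $-mK$ on every normal model, so $\ord_E(s)$ is defined for every prime divisor $E$ over $X$. Put
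$$
V_m=H^0(X,-mK_X),\qquad \lambda(E)=\inf\{\ord_E(s)/m \mid m\geqslant1,\ 0\neq s\in V_m\}.
$$
For a finite-dimensional space $W$ of functions or forms, $\ord_E(W)$ denotes the least order of its elements.

\begin{lem}\label{basic}
Let $(X,\Delta)$ be an $\epsilon$-lc weak log Fano pair. Then $\lambda(E)\leqslant1-\epsilon$ for all $E$, the space $V_m$ defines a birational map for all large $m$, and $(-(K_X+\Delta))^n\leqslant\Vol(-K_X)$.
\end{lem}

\begin{proof}
Put $L=-(K_X+\Delta)$. There is an effective $\mathbb{R}$-Cartier divisor $N$ such that $L-N/j$ is ample for all $j\geqslant 1$. So, given $E$ and $\delta>0$, there is an effective $B\sim_{\mathbb{R}}-K_X$ with $a(E,X,B)>\epsilon-\delta$. Write $B=-K_X+\sum c_l\dv(f_l)$. The vectors $(c_l)$ for which this divisor is effective form a rational polyhedron, so we may take the $c_l$ rational. Then $B=\dv(s)/m$ with $s\in V_m$, and $a(E,X,B)=1-\ord_E(s)/m$. This proves the first assertion.

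Since $-K_X\geqslant L$, a multiple of $-K_X$ is linearly equivalent to an ample Cartier divisor plus an effective divisor. The second assertion follows from Serre's theorem. The third follows from $H^0(X,\lfloor mL\rfloor)\subset V_m$ and the equality $\Vol(L)=L^n$ for nef $L$; see \cite{FKL}.
\end{proof}

\subsection{The Frobenius trace}
Consider a function field over an algebraically closed field of characteristic $p$, with a separating transcendence basis $y$. The letter $q$ always denotes a power of $p$. Every function is uniquely a sum $f=\sum c_\alpha^qy^\alpha$ with $0\leqslant\alpha_\nu<q$. The rule
$$
\Tr\big(f\,(dy)^{1-qm}\big)=c_{(q-1,\dots,q-1)}\,(dy)^{1-m}
$$
is the iterated Cartier operator, twisted by a $q$-th power. It does not depend on $y$, it satisfies $\Tr(s^qg)=s\Tr(g)$, and it preserves regularity on smooth models \cite[\S1.3]{BK}. In particular $\Tr(V_{qm-1})\subset V_{m-1}$.

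Let $Y$ be a smooth projective model of dimension $r$, with a very ample divisor $H$ and a reduced simple normal crossing (snc) divisor $\Sigma$. Degrees are taken with respect to $H$. For a divisor $\Gamma$ on $Y$ put
$$
S(m,\Gamma)=\{s\text{ of level }m\mid \dv(s)\geqslant\Gamma\}=H^0(Y,-mK_Y-\Gamma).
$$
Fix $0<\gamma\leqslant1$ and an integer $b\geqslant0$. For an integral divisor $\Psi=\Psi^+-\Psi^-$ consider the condition
\begin{equation}\label{cond}
\Psi\leqslant(q-1)(1-\gamma)\Sigma+T,\qquad \deg T\leqslant(q-1)\gamma,\qquad \deg\Psi^-\leqslant bq,
\end{equation}
where $T$ is some effective $\mathbb{R}$-divisor.

\begin{lem}\label{surj}
The following holds for all large $q$. Suppose that $\Psi$ satisfies \eqref{cond} and that
$$
-(qm+q-1)K_Y-q\Gamma-\Psi-q(b+r+2)H
$$
is nef. Then $\Tr S(qm+q-1,q\Gamma+\Psi)$ contains a very ample subsystem of $S(m,\Gamma)$.
\end{lem}

\begin{proof}
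An effective divisor $N$ of degree $\delta$ has multiplicity at most $\delta$ at every point, and $\delta H-N$ is nef. To see the latter, let $y\in Y$. Choose a finite linear projection $\pi:Y\to\mathbb{P}^r$ that is \'etale at $y$ and whose fiber through $y$ misses $N\setminus\{y\}$. Then $\pi^*\pi_*N-N$ is a member of $|\delta H-N|$ avoiding $y$.

Put $L=-(qm+q-1)K_Y-q\Gamma-\Psi^+$. By the above, $L-q(r+2)H$ is nef. Let $\mathrm{Fr}$ be the $q$-th power Frobenius. We claim that
$$
\Tr:\mathrm{Fr}_*\OO_Y(L)\to\OO_Y(-mK_Y-\Gamma)
$$
is surjective. At a closed point with maximal ideal $\mm$, this means that a local equation of $\Psi^+$ is not in the Frobenius power $\mm^{[q]}$. Put $e=\lfloor(q-1)\gamma\rfloor$. Then $\Psi^+\leqslant(q-1-e)\Sigma+\lfloor T\rfloor$, and $\lfloor T\rfloor$ has multiplicity at most $e$. In coordinates adapted to $\Sigma$, an equation of the right-hand side therefore contains a monomial with all exponents less than $q$. This proves the claim.

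By Fujita's vanishing theorem \cite{Fuj}, for large $q$ the sum of $qH$ and any nef divisor has no higher cohomology. So $\mathrm{Fr}_*\OO_Y(L)\otimes\OO_Y(-H)$ is $0$-regular, and hence globally generated. The traces of its sections form a base point free subsystem of $|-mK_Y-\Gamma-H|$. The product of this subsystem with $H^0(Y,H)$ is very ample and lies in $\Tr H^0(Y,L)$.
\end{proof}

We allow $r=0$. In that case all divisors are zero, ``very ample'' means nonzero, and the lemma is trivial.

\subsection{Specialization}\label{ss:spec}
Fix a non-principal ultrafilter on the set of indices $i\in\mathbb{N}$. The words \emph{almost all}, \emph{bounded} and \emph{tends to}, and the symbol $o(1)$, refer to it.

Let $\kappa_i$ be fields whose characteristics tend to infinity. Their ultraproduct $\kappa$ has characteristic zero. A finite collection of varieties, morphisms, divisors and rational forms over $\kappa$ is defined over a finitely generated subring $R$. The inclusion $R\subset\kappa$ comes from homomorphisms $R\to\kappa_i$, defined for almost all $i$, and base change gives the \emph{specializations} of the collection. Any dense open subset of $\Spec R$ contains the image of $\Spec\kappa_i$ for almost all $i$. So smoothness, geometric normality and integrality, the snc property, very ampleness, intersection numbers and numerical triviality pass to almost all specializations. The formation of $H^0$ of a fixed line bundle commutes with them.

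Conversely, geometrically integral subvarieties of bounded degree in a fixed projective space are parametrized by a scheme of finite type over $\mathbb{Z}$ \cite[\S2]{Gro}. Hence a sequence of such varieties over the $\kappa_i$ is the specialization of a geometrically integral variety over $\kappa$.

\subsection{A discrepancy estimate}
In this subsection $\kappa$ is any field of characteristic zero.

\begin{prop}\label{margin}
Let $Y$ be a smooth projective variety over $\kappa$, let $\sigma\neq0$ be a form of level $\ell\geqslant 1$, let $\Pi$ be an effective divisor, and let $0<\epsilon\leqslant1$. There is $t>0$ with the following property. Suppose that $N\geqslant1$, that $1\in W\subset H^0(Y,N\Pi)$, and that
$$
\Phi(E):=1-\frac{\ord_E(\sigma)}{\ell}-\frac{\ord_E(W)}{N}\geqslant\epsilon
$$
for all prime divisors $E$ over $Y$. Then $\Phi(E)\geqslant-t\ord_E(W)/N$ for all $E$.
\end{prop}

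Put $F_r=\kappa(\tau,x_1,\dots,x_r)$. For a finite extension $F$ of $F_r$, let $\Val(F)$ be the set of valuations $v=\ord_E/e(v)$, where $E$ is a prime divisor on a model of $F/\kappa$ and $e(v)=\ord_E(\tau)>0$. Put
$$
a(v)=\frac{1+\ord_E(\tau^{-1}d\tau\wedge dx_1\wedge\dots\wedge dx_r)}{e(v)}.
$$
By the ramification formula, $a(v)$ is unchanged when $v$ is extended to a finite extension.

We also use finitely many auxiliary variables $U$ with fixed rational weights. Valuations are extended by $v(\sum c_\beta U^\beta)=\min_\beta(v(c_\beta)+\operatorname{weight}(U^\beta))$. We say that a function on $\Val(F_r)$ has \emph{complexity at most $\delta$} if it has the form
$$
\phi(v)=a(v)+v(g/f)/N,
$$
where $N\geqslant1$ and $f,g\in F_0[x,U]$ are nonzero and of degree at most $\delta N$ in $x$.

If $\mathsf{s}_j$ is the $j$-th elementary symmetric function of nonzero elements $h_1,\dots,h_m$, then
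\begin{equation}\label{sym}
v(\mathsf{s}_j)\geqslant j\min_l v(h_l),
\end{equation}
with equality if the minimum is attained exactly $j$ times.

\begin{lem}\label{discs}
Given $r\geqslant 0$, $\epsilon>0$ and $\delta\geqslant1$, there is $t>0$ with the following property. If $\phi$ has complexity at most $\delta$ and $\phi(v)\geqslant\epsilon/e(v)$ for all $v\in\Val(F_r)$, then $\phi\geqslant t$.
\end{lem}

\begin{proof}
For $r=0$ the only valuation is $\ord_\tau$, and we take $t=\epsilon$. Let $r\geqslant1$, $F=F_{r-1}$ and $x=x_r$. Extend each $w\in\Val(F)$ to $\overline{F}$. For $\alpha\in\overline F$ and $s\in\mathbb{Q}$ put
$$
w_{\alpha,s}\Big(\sum c_j(x-\alpha)^j\Big)=\min_j\,(w(c_j)+js).
$$
This valuation depends only on the disc $\{\beta\mid w(\beta-\alpha)\geqslant s\}$. It is monomial in $x-\alpha$ over $F(\alpha)$. So it defines an element of $\Val(F_r)$, and $a(w_{\alpha,s})=a(w)+s$.

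Every $v\in\Val(F_r)$ arises in this way. Indeed, its restriction $w$ to $F$ is divisorial, and the residue extension is transcendental. Factoring a function with transcendental residue over $\overline{F}$, we find some $(x-\alpha)/c$ with transcendental residue.

\textbf{Step 1: a minimizing disc.} Fix $w$. Let $\mathcal{R}$ consist of $0$ and the roots, in $x$, of the $U$-coefficients of $f$ and $g$. If a disc misses $\mathcal{R}$, enlarging it until it meets $\mathcal{R}$ lowers $\phi$. For each $\alpha$, the function $s\mapsto\phi(w_{\alpha,s})$ is positive and piecewise linear, with finitely many rational breaks and slopes of absolute value at most $\delta+1$. So $\phi$ attains a minimum $\phi_*(w)$ over $w$, say at $w_{\alpha,s}$.

There the left slope is at most zero. The function $w_{\alpha,s}(g)$ is non-decreasing in $s$. The left slope of $w_{\alpha,s}(f)$ is the number of roots in the disc of some $U$-coefficient $f_0$ of $f$. Hence the disc contains at least $N$ of the at most $\delta N$ roots of $f_0$, counted with multiplicity.

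\textbf{Step 2: a lower bound for $\phi_*$.} The conjugates of this disc under the decomposition group of $w$ are equal or disjoint, so there are at most $\delta$ of them. The mean of the roots of $f_0$ in the disc lies in the disc and is fixed by its stabilizer. So we may assume that $\alpha$ lies in an extension of degree at most $\delta$ of the henselization of $F$. The value group of this extension is $\frac1e\mathbb{Z}$ with $e\leqslant\delta e(w)$.

Put $Q=\lceil2(\delta+1)/\epsilon\rceil$. Dirichlet's theorem gives $1\leqslant l\leqslant Q$ and $s'\in\frac1{le}\mathbb{Z}$ with $|s-s'|\leqslant1/(Qle)$. Since $e(w_{\alpha,s'})\leqslant le$, we get
$$
\phi_*(w)\geqslant\frac{\epsilon}{le}-\frac{\delta+1}{Qle}\geqslant\frac{\epsilon'}{e(w)},\qquad\text{where }\epsilon'=\frac{\epsilon}{2Q\delta}.
$$

\textbf{Step 3: induction.} Fix $w_0\in\Val(F)$ and take $s$ and $f_0$ from Step 1 for $w_0$. Let $\alpha_1,\dots,\alpha_m$ be all the roots of $f_0$. Let $u$ be a new auxiliary variable of weight $s$, and put $h_l=(g/f)|_{x=\alpha_l+u}$. For every $w$,
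$$
\phi_*(w)\leqslant a(w)+s+\min_l w(h_l)/N.
$$
For $w=w_0$ equality holds, and the minimum is attained $j\geqslant N$ times. By \eqref{sym}, the function
$$
\phi'(w)=a(w)+\frac{w\big(u^{Nj}\,\mathsf{s}_j(h_1,\dots,h_m)\big)}{Nj}
$$
satisfies $\phi'\geqslant\phi_*$ and $\phi'(w_0)=\phi_*(w_0)$.

Write $\mathsf{s}_j$ with denominator $\prod_lf(\alpha_l+u)$. The numerator and the denominator are symmetric in the $\alpha_l$, of degree at most $\delta N$ in each. Multiply both by the $\lfloor\delta N\rfloor$-th power of the leading coefficient of $f_0$. They become polynomials of degree at most $2\delta^2N^2\leqslant2\delta^2Nj$ in $x_1,\dots,x_{r-1}$. So $\phi'$ has complexity at most $2\delta^2$. By Step 2 and induction, $\phi_*(w_0)\geqslant t(r-1,\epsilon',2\delta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{margin}]
Choose a finite morphism $Y\to\mathbb{P}^r$, of degree $\rho$, with affine coordinates $x$. Then $F=\kappa(Y)(\tau)$ has degree $\rho$ over $F_r$. For $v\in\Val(F)$ put
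$$
\phi(v)=a(v)-v\big(\sigma(dx)^\ell\big)/\ell+\max\{-v(W)/N,\,1\}.
$$
If $v$ is trivial on $\kappa(Y)$, then $v=\ord_\tau$ and $\phi(v)=1$. Otherwise $e(v)v$ restricts to $c\ord_E$ with an integer $c\geqslant1$. Since $E\times\mathbb{A}^1$ and $\{\tau=0\}$ cross normally, $e(v)a(v)\geqslant c(1+\ord_E(dx))$. In both cases $\phi(v)\geqslant\epsilon/e(v)$.

Let $f_\nu$ be a basis of $W$. Give the variables $U_\nu$ weight $0$ and a further variable $U_0$ weight $-N$. Then
$$
\phi(v)=a(v)+\frac{v(h)}{\ell N},\qquad h=\big(\sigma(dx)^\ell\big)^{-N}\Big(U_0+\sum U_\nu f_\nu\Big)^{-\ell}.
$$
We can write $h=g/f$, where the $U$-coefficients of $f$ and $g$ are sections of the pullback of $\OO(CN)$, with $C$ independent of $N$ and $W$. The symmetric functions $\mathsf{s}_j$ of the conjugates of $h$ are ratios of coefficients of the norm of $fT-g$, where $T$ is an indeterminate. So they have degree at most $\rho CN$ in $x$.

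Let $w_0\in\Val(F_r)$. By \eqref{sym}, for a suitable $j$ the function $a(w)+w(\mathsf{s}_j)/(j\ell N)$ is at least $\min_{v|w}\phi(v)$, with equality at $w_0$. This minimum is at least $\epsilon/(\rho e(w))$. So Lemma \ref{discs} gives $\phi\geqslant t$, with $t$ independent of $N$ and $W$.

Finally let $E$ be a prime divisor with $u:=-\ord_E(W)/N>0$. Extend $\ord_E/u$ monomially by $v(\tau)=1$. Then $\Phi(E)/u=\phi(v)\geqslant t$.
\end{proof}

\section{Bounding the volumes I: a fibration}\label{s:I}

In Sections \ref{s:I}--\ref{s:IV} we fix a sequence of $n$-dimensional $\epsilon$-lc weak log Fano pairs $(X_i,\Delta_i)$ over fields $k_i$ whose characteristics $p_i$ tend to infinity. We drop the index $i$, and all assertions are made for almost all $i$. The letter $C$ denotes constants independent of $i$. In contrast, ``for large $q$'' refers to a fixed $i$, and the threshold may depend on everything chosen before $q$.

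\subsection{A filtered ring}
Let $m_0\geqslant1$ be minimal such that $V_{m_0}$ contains forms $s_0,\dots,s_n$ whose ratios $\xi_\nu=s_\nu/s_0$ are a separating transcendence basis of $k(X)$. The form $w=s_0^{n+1}d\xi_1\wedge\dots\wedge d\xi_n$ is locally the Wronskian of the $s_\nu$, so it lies in $V_{(n+1)m_0-1}$. Put
$$
\ell=(n+2)m_0-1,\qquad\sigma=s_0w\in V_\ell,\qquad D=\dv_X(\sigma),
$$
$$
A_j=V_{j\ell}/\sigma^j=H^0(X,jD),\qquad X^\circ=X_{\rm reg}\setminus\operatorname{Supp}D.
$$
Then $\xi_\nu\in A_1$, and $\xi:X^\circ\to\mathbb{A}^n$ is \'etale. Let $\partial^{(\alpha)}$ be the Hasse derivatives with respect to $\xi$.

\begin{lem}\label{ring}
For $j\geqslant 1$ the following hold.
\begin{enumerate}
\item $\partial^{(\alpha)}A_j\subset A_{j+3|\alpha|}$.
\item If $f=\sum c_\alpha^q\xi^\alpha\in A_{qj}$ with $0\leqslant\alpha_\nu<q$, then $c_\alpha\in A_{j+n+2}$.
\item $A_{2n+3}$ generates the field $k(X)$, and for every $E$ over $X$,
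$$
\ord_E(A_{j+2n+2})\leqslant j\big(\ell\lambda(E)-\ord_E(\sigma)\big).
$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The derivatives preserve regularity on $X^\circ$. Let $E$ be a component of $D$, with local ring $\OO$, uniformizer $z$ and \'etale coordinates $y$. The map $(s_0:\dots:s_n)$ is defined at the generic point of $E$. Let $\zeta\in\OO^n$ be its coordinates in a standard affine chart. Put $\mathbf{J}=\partial\zeta/\partial y$ and $J=\det\mathbf{J}$. Then $\ord_E(J)\leqslant\ord_E(w)\leqslant\ord_E(D)$.

Consider the Taylor homomorphism $\mathcal{T}f=\sum\partial^{(\alpha)}f\cdot u^\alpha$. The formulas for the change of chart show that $\mathcal{T}\zeta-\zeta$ has entries in $(u)\OO[[u]]$. For $v=\mathcal{T}y-y$ we have $\mathcal{T}\zeta-\zeta=\mathbf{J}v+Q(v)$, where $Q$ has coefficients in $\OO$ and order at least two. Substitute $v=Jv'$ and $u=J^2u'$, and multiply by the adjugate of $\mathbf{J}$ divided by $J^2$. We get
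$$
v'+Q'(v')=R(u'),
$$
where $Q'$ and $R$ have coefficients in $\OO$ and orders at least two and one respectively. So $v'$ has entries in $(u')\OO[[u']]$. Hence $\mathcal{T}\OO\subset\OO[[u']]$, and $\mathcal{T}z/z$ is a unit of $\OO[[u'/z]]$. It follows that $\mathcal{T}f\in f\cdot\OO[[u/(zJ^2)]]$ for every $f\in k(X)$. As $\ord_E(zJ^2)\leqslant3\ord_E(D)$, this proves (1).

(2) We have $c_\alpha\,d\xi=\Tr(f\xi^\beta d\xi)$ with $\beta_\nu=q-1-\alpha_\nu$, and $-(n+1)D\leqslant\dv(d\xi)\leqslant D$. Since $q>n$, the poles of $f\xi^\beta d\xi$ are bounded by $q(j+n+1)D$. So the poles of its trace are bounded by $(j+n+1)D$.

(3) By (2), every element of $\bigcup A_l$ is a polynomial in elements of $A_{n+3}$. This gives the first assertion. Again by (2),
$$
\ord_E(A_{qj})\geqslant q\ord_E(A_{j+n+2})+qn\ord_E(A_1)\geqslant q\ord_E(A_{j+2n+2}).
$$
By subadditivity, $\ord_E(A_l)/l$ converges to its infimum $\ell\lambda(E)-\ord_E(\sigma)$. Divide by $q$ and let $q\to\infty$.
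\end{proof}

\subsection{The subvariety $G$}
Let $\KK$ be an algebraically closed extension of $k$ of infinite transcendence degree. For $k\subset k'\subset\KK$ write $A_{j,k'}=k'\otimes_kA_j$ and $V_{m,k'}=k'\otimes_kV_m$. A $\KK$-point of $X$ is \emph{generic} if it lies over the generic point of $X$. The group $\operatorname{Aut}(\KK/k)$ acts transitively on generic points.

For $x\in X^\circ(\KK)$ and an integer $a\geqslant1$, let $Z_a(x)\subset X^\circ_\KK$ be the common zero set of all $f\in A_{j,\KK}$, $j\geqslant1$, with $\ord_xf\geqslant aj$. It contains $x$, it grows with $a$, and it is cut out by equations over $k(x)$.

Let $y\in Z_a(x)$, $0\neq f\in A_{j,\KK}$ and $b=\ord_yf$. Some derivative of $f$ of order $b$ is nonzero at $y$. By Lemma \ref{ring}(1), $\ord_xf-b<a(j+3b)$. Thus
\begin{equation}\label{diff}
\ord_xf\leqslant aj+4a\ord_yf\qquad\text{for }y\in Z_a(x).
\end{equation}
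If $f$ is nonzero at a point of $Z_a(y)$, then $\ord_yf<aj$. So \eqref{diff} gives
\begin{equation}\label{trans}
Z_a(y)\subset Z_{5a^2}(x)\qquad\text{for }y\in Z_a(x).
\end{equation}

Fix a generic point $x$. For each $a$, the number $\dim_xZ_a(x)$ takes one value for almost all $i$. This value is non-decreasing in $a$, so it is eventually a constant $r$. Hence there are a fixed $a$ and integers $a'=a'_i\to\infty$ with
$$
\dim_xZ_a(x)=\dim_xZ_{a'}(x)=r.
$$
Let $G$ be an $r$-dimensional component of $Z_a(x)$ through $x$. It is also a component of $Z_{a'}(x)$. Put
$$
d=n-r,\qquad\mu=(a'-a)/(4a),
$$
so that $\mu\to\infty$.

\begin{lem}\label{unique}
$G$ is the only $r$-dimensional component of $Z_a(x)$ through $x$. If $y$ is a generic point of $G$ over $\overline{k(x)}$, then some element of $\operatorname{Aut}(\KK/k)$ sends $y$ to $x$ and preserves $G$. In particular $G$ is smooth at $x$.
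\end{lem}

\begin{proof}
The point $y$ specializes to $x$, so it is generic in $X$. It lies on no component of $Z_{a'}(x)$ other than $G$. By \eqref{trans}, every $r$-dimensional component of $Z_a(y)$ through $y$ lies in $Z_{a'}(x)$, and so it equals $G$. Now apply any automorphism sending $y$ to $x$.
\end{proof}

By uniqueness, $G$ is the support of $\mathcal{G}_\KK$ for an integral closed subscheme $\mathcal{G}\subset X^\circ_{k(x)}$.

\begin{lem}\label{socle}
Let $k'$ be $k(x)$ or $\KK$. Let $(\OO,\mm)$ be the local ring of $X_{k'}$ at the generic point of $\mathcal{G}$ or $G$ respectively.
\begin{enumerate}
\item Let $t_1,\dots,t_d$ be any regular system of parameters, and let $\nn$ be $\mm$ or $(t_1^2,t_2,\dots,t_d)$. For large $q$, the socle of $\OO/\nn^{[q]}$ is generated by an element of $A_{j,k'}$ with $j\leqslant(n+2)q/\mu$.
\item $A_{n+3,k'}$ contains a regular system of parameters of $\OO$.
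\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $d\geqslant 1$. For $f\in A_{j,k'}$ we have $\ord_xf\leqslant aj+4a\ord_\mm f$. If $k'=\KK$, this is \eqref{diff}. If $k'=k(x)$, regard $X^\circ_{k'}$ as a localization of the smooth $k$-variety $X^\circ\times X^\circ$, with $x$ as the generic point of the diagonal. Orders are then detected by Hasse derivatives in both factors. Those in the first factor preserve $A_{j,k'}$, so the proof of \eqref{diff} applies.

(1) Since $G$ is a component of $Z_{a'}(x)$, there are finitely many $f_l\in A_{j_l,k'}$ with $\ord_\mm f_l\geqslant\mu j_l$ that generate an $\mm$-primary ideal $\mathfrak{a}$. Take a product $g'$ of the $f_l$ that is not in $\nn^{[q]}$ and has as many factors as possible. Since $\mm^{(d+1)q}\subset\nn^{[q]}$, we have $g'\in A_{j,k'}$ with $j\leqslant(d+1)q/\mu$. By maximality, $g'\mathfrak{a}\subset\nn^{[q]}$.

Because $G$ contains a generic point, $\OO$ is a localization of $\bigcup_jA_{j,k'}$. Fix generators of $\mm$ in this ring, and an integer $e$ with $\mm^e\subset\mathfrak{a}$. Multiplying $g'$ by fewer than $e$ of these generators gives a nonzero element of the socle, which has length one. This increases $j$ by an amount independent of $q$.

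(2) Otherwise $A_{n+3,k'}\cap\mm\subset\nn=(t_1^2,t_2,\dots,t_d)$ for some choice of parameters. The element $g$ given by (1) lies in $A_{q,k'}$. Modulo $\nn^{[q]}$ it is a unit times $t_1^{2q-1}(t_2\cdots t_d)^{q-1}$, so $g\in\mm^{[q]}\setminus\nn^{[q]}$.

The ring $\OO$ is free over its subring of $q$-th powers, with basis $\{\beta\xi^\alpha\}$, where $\beta$ runs over a basis of $k'$ over $k'^q$. Write $g=\sum c_{\beta\alpha}^q\beta\xi^\alpha$. All $c_{\beta\alpha}$ lie in $\mm$, and one of them is not in $\nn$. By Lemma \ref{ring}(2) they lie in $A_{n+3,k'}$. This is a contradiction.
\end{proof}

\begin{lem}\label{hilbert}
We have $\dim(A_{j,\KK}|_G)\leqslant Cj^r$ for all $j\geqslant1$. Moreover, every nonzero element of $A_{j,\KK}|_G$ vanishes to order at most $Cj^r$ at $x$.
\end{lem}

\begin{proof}
Take regular parameters $f_1,\dots,f_d\in A_{n+3,\KK}$ along $G$, and a subspace $W\subset A_{j,\KK}$ mapping isomorphically onto $A_{j,\KK}|_G$. A sum $\sum_{|\beta|\leqslant j}u_\beta f^\beta$, with $u_\beta\in W$ not all zero, lies in $A_{(n+4)j,\KK}$ and has order at most $j$ along $G$. By \eqref{diff} its order at $x$ is at most $a(n+8)j$. Hence
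$$
\binom{j+d}{d}\dim W\leqslant\binom{a(n+8)j+n}{n},
$$
which gives the first assertion.

Let $h\in A_{j,\KK}|_G$ have order $e\geqslant1$ at $x$. Choose local coordinates $y_1,\dots,y_r$ on $G$ among the $\xi_\nu-\xi_\nu(x)$. The functions $h^ly^\beta$ with $0\leqslant l<e$ and $|\beta|<e$ are linearly independent and lie in $A_{(j+1)e,\KK}|_G$. So $e^{r+1}/r!\leqslant C((j+1)e)^r$, which gives the second assertion.
\end{proof}

The next lemma rules out inseparability.

\begin{lem}\label{separable}
$\mathcal{G}$ is geometrically reduced. In other words, $G$ is defined over $k(x)$.
\end{lem}

\begin{proof}
We may assume that $r,d\geqslant1$. Take regular parameters $f_1,\dots,f_d\in A_{n+3,k(x)}$ along $\mathcal{G}$. Write $(\xi',\xi)$ for the coordinates on $X^\circ\times X^\circ$, so that $\xi'=\xi(x)$. Since $k$ is perfect, the Jacobian matrix of the $f_l$ with respect to $(\xi',\xi)$ has rank $d$ on $\mathcal{G}$. It suffices to show that $(\partial f_l/\partial\xi_\nu)$ already has rank $d$ there.

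Suppose not. By Cramer's rule and Lemma \ref{ring}(1), there is a combination $f=\sum c_lf_l\in A_{C,k(x)}$, with the $c_l$ not all zero on $G$, such that all $\partial f/\partial\xi_\nu$ vanish on $G$. Then some $\partial f/\partial\xi'_\nu$ does not vanish on $G$. For this $\nu$ put $\nabla=\partial/\partial\xi'_\nu+\partial/\partial\xi_\nu$.

Expand $f$ at $x$ as a series in $k(x)[[u]]$, where $u=\xi-\xi'$. Since $\nabla u=0$, the derivation $\nabla$ acts on this series through its coefficients. Let $u=\psi(y)$, with $\psi\in\KK[[y_1,\dots,y_r]]^n$, parametrize $G$ at $x$. Then
\begin{equation}\label{formal}
f(\psi)=0,\qquad(\partial f/\partial u)(\psi)=0,\qquad(\nabla f)(\psi)\neq0.
\end{equation}
By Lemma \ref{hilbert}, the last series has bounded order. So \eqref{formal} remains true when we pass, coefficient by coefficient, to the ultraproducts of the fields $k(x)\subset\KK$. These ultraproducts have characteristic zero, so $\nabla$ extends from the smaller to the larger. Applying it to $f(\psi)=0$ gives $(\nabla f)(\psi)+(\partial f/\partial u)(\psi)\cdot\nabla\psi=0$. This contradicts \eqref{formal}.
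\end{proof}

\subsection{A bounded model of the generic fiber}
Let $F$ be the smallest field of definition of $G$ containing $k$. By Lemma \ref{separable}, $F\subset k(x)$. An automorphism of $\KK/k$ preserving $G$ fixes $F$ pointwise. So by Lemma \ref{unique}, $x$ is a generic point of $G$ over $F$. Identify $k(x)$ with $k(X)$. Then $k(X)=F(G)$ is a regular extension of $F$. Thus $G$ is birational to the geometric generic fiber of the rational fibration defined by $F\subset k(X)$.

Choose a separating transcendence basis $z_1,\dots,z_d$ of $F/k$, and complete it by $y_1,\dots,y_r$ to one of $k(X)/k$. The functions $t_l=z_l-z_l(x)$ on $X_\KK$ are regular parameters along $G$. We restrict forms to $G$ by the rule
$$
\big(f\,(dz\wedge dy)^{-m}\big)|_G=f|_G\,(dy)^{-m}.
$$
This identifies forms of $k(X)/k$ with forms of $k(X)/F$. It preserves orders along prime divisors on smooth $F$-models, and these are prime divisors over $X$.

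Let $\kappa$ be the ultraproduct of the fields $F$.

\begin{prop}\label{model}
There is a smooth projective geometrically integral variety $Y_\infty$ over $\kappa$, with a reduced snc divisor $\Sigma$, whose specialization $Y$ is a model of $k(X)/F$ with the following properties.
\begin{enumerate}
\item There is an effective divisor $\Pi$ on $Y_\infty$ such that, for every fixed $j$, the space $F\cdot A_j\subset k(X)$ is the specialization of a subspace $W_j\subset H^0(Y_\infty,j\Pi)$.
\item The divisors $\Lambda=\sum_{E\subset Y}\lambda(E)E$ and $P=\dv_Y(\sigma)-\ell\Lambda$ are supported on $\Sigma$ and have bounded coefficients. Moreover $\Lambda\leqslant(1-\epsilon)\Sigma$ and $P\geqslant0$.
\end{enumerate}
The same holds for every higher smooth projective model, with any snc divisor containing the exceptional divisors and the preimage of $\Sigma$.
\end{prop}

\begin{proof}
The space $F\cdot A_{2n+3}$ defines a birational map of $G$, by Lemma \ref{ring}(3). By Lemma \ref{hilbert}, the image has bounded degree in a projective space of bounded dimension. So it is the specialization of a variety over $\kappa$, and the coordinate functions give $W_{2n+3}$. Let $Y_\infty$ be any smooth projective model of this variety, and let $\Pi$ be the polar divisor of $W_{2n+3}$ on it. Lemma \ref{ring}(3) with $j=1$ says that $P\leqslant\Pi$. By the definition of $\lambda$, we have $P\geqslant0$, and the poles of $A_j$ are bounded by $jP$. This proves (1).

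Next we show that $d\xi$, viewed as a form over $F$, is the specialization of a rational $r$-form $\theta$ on $Y_\infty$. Since $G$ is defined over $F$, Lemma \ref{socle}(2) gives regular parameters $f_l=\sum_\nu b_{l\nu}\otimes h_\nu$ along $G$, with $b_{l\nu}\in F$ and $h_\nu\in A_{n+3}$. In $k(X)$ we have $\sum_\nu b_{l\nu}h_\nu=0$. The $d$ differentials
$$
\sum_\nu b_{l\nu}\,dh_\nu=-\sum_\nu h_\nu\,db_{l\nu}\in\Omega^1_{k(X)/k}
$$
are linearly independent, since the left side is the differential of $f_l$ at $x$. Wedge them together and with a suitable product $d\xi_I$ of $r$ of the $d\xi_\nu$. We obtain $g_1\,d\xi=g_2\,dz\wedge d\xi_I$ with nonzero $g_1,g_2\in F\cdot A_C$. By (1), this gives $\theta$.

Now choose $Y_\infty$ so that $\Pi$ and $\dv(\theta)$ are supported on an snc divisor $\Sigma$. The divisors $P_0=\dv(s_0)-m_0\Lambda$ and $P_1=\dv(w)-(\ell-m_0)\Lambda$ are effective, and $P_0+P_1=P\leqslant\Pi$. From $w=s_0^{n+1}d\xi$ we get
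$$
\Lambda=P_1-(n+1)P_0-\dv(\theta).
$$
This proves (2). The same argument applies to higher models.
\end{proof}

\section{Bounding the volumes II: lifting from the fiber}\label{s:II}

In this section we show that $\ell$ is bounded and that $d=0$. We also write $Y$ for its base change to $\KK$, which is a smooth projective model of $G$. Fix a very ample divisor $H$ on $Y_\infty$. Then $\deg P$ and $\deg\Lambda^-$ are bounded. Put $\eta=(n+3)/\mu=o(1)$.

\subsection{The lifting step}
Call $g\in V_{m,\KK}$ \emph{$q$-admissible} if, at the generic point of $G$,
$$
g\equiv(t_1\cdots t_d)^{q-1}u\pmod{(t_1^q,\dots,t_d^q)}
$$
for a local generator $u$ of $\OO(-mK_X)$. In this case put $\res g=u|_G$. If $s\in V_{m',\KK}$ and $q$ divides $m+m'+1$, then computing in the coordinates $(t,y)$ gives
\begin{equation}\label{adj}
\Tr(gs)|_G=\Tr(\res g\cdot s|_G).
\end{equation}

For large $q$ there are $q$-admissible forms of every level $m\geqslant\eta\ell q$. Indeed, take the element of $A_{j,\KK}$ given by Lemma \ref{socle}(1), and multiply it by $\sigma^j$ and by a nonzero element of $V_{m-j\ell}$. The latter exists because $m-j\ell\geqslant\ell q/\mu$ is large. Nonzero forms defined over $k$ do not vanish on $G$.

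Let $c\neq0$ be either the restriction of an element of $V_{m,\KK}$ or the residue of a $q$-admissible one. Then
\begin{equation}\label{small}
\dv(c)-m\Lambda\ \text{ is effective, of degree }\ \frac{m}{\ell}\deg P.
\end{equation}
The degree is determined by the linear equivalence class, and effectivity is clear for restrictions. For residues, spread the $F$-variety $Y$ out to a smooth family $\mathcal{Y}$ over a smooth $k$-variety with function field $F$. After shrinking the base, $V_m$ consists of sections of $\mathcal{M}=\OO(-mK_{\mathcal{Y}}-\lceil m\Lambda\rceil)$. Consider the thickening $t_1^q=\dots=t_d^q=0$ of the fiber $Y\subset\mathcal{Y}_\KK$. By flatness, the restriction of $\mathcal{M}$ to it has a filtration with quotients $\mathcal{M}|_Y$, whose last step is $(t_1\cdots t_d)^{q-1}\mathcal{M}|_Y$. A section that lies in the last step generically lies in it everywhere. So $\res g\in H^0(Y,\mathcal{M}|_Y)$.

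We say that a subspace $W\subset V_{m,\KK}$ \emph{realizes} a divisor $\Gamma$ on $Y$ if $W|_G$ contains a very ample subsystem of $S(m,\Gamma)$. The ring $\bigcup_jA_{j,\KK}|_G$ has fraction field $\KK(Y)$. By clearing denominators, we see that every very ample class on $Y$ has the form $-mK_Y-\Gamma$, where $m\geqslant1$ and $V_{m,\KK}$ realizes $\Gamma$. We write $W^j$ for the span of the products of $j$ elements of $W$.

\begin{lem}\label{lift}
Fix $\gamma$ and $b$. Suppose that $W\subset V_{m,\KK}$ realizes $\Gamma$ and that
\begin{equation}\label{positive}
-mK_Y-\Gamma-2(b+r+2)H\ \text{ is nef}.
\end{equation}
Let $m'\geqslant0$ and let $\Gamma'$ be a divisor on $Y$. Suppose that for every large $q$ we are given an integer $j\geqslant q/2$ and a $q$-admissible form $g$ of level $qm'+q-1-jm$ such that
$$
\Psi=\dv(\res g)+j\Gamma-q\Gamma'
$$
satisfies \eqref{cond}. Then for large $q$ the space $\Tr(gW^j)\subset V_{m',\KK}$ realizes $\Gamma'$.
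\end{lem}

\begin{proof}
By Serre vanishing, $W^j|_G\supset S(jm,j\Gamma)$ for large $j$. Moreover
$$
\res g\cdot S(jm,j\Gamma)=S(qm'+q-1,q\Gamma'+\Psi),
$$
and the class of this linear system is $j(-mK_Y-\Gamma)$. Now apply \eqref{adj} and Lemma \ref{surj}.
\end{proof}

\subsection{Lowering the level}

\begin{prop}\label{level}
The integer $\ell$ is bounded.
\end{prop}

\begin{proof}
Suppose that $\ell\to\infty$.

\textbf{Case 1: $r=0$.} Here $G=\{x\}$. Since $\eta\ell=o(m_0)$, we can multiply the socle elements of Lemma \ref{socle}(1) by nonzero forms over $k$ to get elements of $V_{qm_0-1,\KK}$. Their traces lie in $V_{m_0-1,\KK}$. For $\nn=\mm$ the trace is nonzero at $x$. For $\nn=(t_1^2,t_2,\dots,t_n)$ it is a unit times $t_1$ modulo $\nn$. Permuting the $t_l$, we see that $V_{m_0-1}$ separates $1$-jets at the generic point $x$. This contradicts the minimality of $m_0$.

\textbf{Case 2: $r\geqslant1$.} Base change $Y_\infty$ to the ultraproduct of the fields $\KK$, and let $\Lambda_\infty$ be the coefficientwise limit of $\Lambda$. Since $K_Y+\Lambda\equiv-P/\ell$, we have $K_{Y_\infty}+\Lambda_\infty\equiv0$. By Dirichlet's theorem there are an integer $N\geqslant1$ and an integral divisor $R$ supported on $\Sigma$ with $R-N\Lambda_\infty$ as small as we like. Integral classes are discrete in $N^1(Y_\infty)_{\mathbb{R}}$. So we can fix $N$ and $R$, independent of $i$, such that
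$$
NK_Y+R\equiv0,\qquad\deg|R-N\Lambda|\leqslant\epsilon/3.
$$
Here $|\cdot|$ is the coefficientwise absolute value. Put $\gamma=\epsilon$ and fix $b\geqslant\deg\Lambda^-+1$. Put $\rho=(N/\ell+2\eta)\deg P=o(1)$, and fix an index $i$ for which $\rho\leqslant\epsilon/3$.

Suppose that $V_{m,\KK}$ realizes a divisor $\Gamma$ satisfying \eqref{positive}. Such a pair $(m,\Gamma)$ exists. By \eqref{small}, $\Theta=\Gamma-m\Lambda$ is effective, and
$$
\deg\Theta+\deg(-mK_Y-\Gamma)=\frac m\ell\deg P.
$$
In particular
\begin{equation}\label{lower}
m\geqslant\ell/\deg P>N.
\end{equation}

We claim that $V_{m-N,\KK}$ realizes $\Gamma-R$. For large $q$ choose an integer $m_q$ with $\eta\ell q\leqslant m_q\leqslant2\eta\ell q$ such that
$$
(q-j)m=q(N-1)+1+m_q
$$
for an integer $j$. Then $0\leqslant(q-j)\frac m\ell\deg P\leqslant\rho q$, so $q/2\leqslant j\leqslant q$ by \eqref{lower}. Take a $q$-admissible form $g$ of level $m_q=q(m-N)+q-1-jm$, and write $\dv(\res g)=m_q\Lambda+\Theta_g$. For $\Gamma'=\Gamma-R$ we get
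$$
\Psi=(q-1)\Lambda+q(R-N\Lambda)+\Theta_g-(q-j)\Theta.
$$
The divisors $\Theta_g$ and $(q-j)\Theta$ are effective of degree at most $\rho q$. So \eqref{cond} holds with $T=q|R-N\Lambda|+\Theta_g$, and Lemma \ref{lift} proves the claim.

Since $NK_Y+R\equiv0$, the pair $(m-N,\Gamma-R)$ again satisfies \eqref{positive}. So the step can be repeated indefinitely, which contradicts \eqref{lower}.
\end{proof}

From now on we may assume that $\ell$ is constant.

\begin{prop}\label{complement}
After replacing $(Y_\infty,\Sigma)$ by a higher model, there are a fixed $N$ and a form $\varphi\in V_{N,F}$ such that $B=\frac1N\dv(\varphi|_G)$ is the specialization of a $\mathbb{Q}$-divisor $B\sim_{\mathbb{Q}}-K_{Y_\infty}$ supported on $\Sigma$, and
$$
\Lambda\leqslant B\leqslant(1-1/N)\Sigma.
$$
\end{prop}

\begin{proof}
If $r=0$, take $\varphi=\sigma$. Let $r\geqslant1$. The divisor $\dv(\sigma)=\ell\Lambda+P$ is supported on $\Sigma$ with bounded coefficients, so $\sigma$ is the specialization of a form on $Y_\infty$. Put $e=2n+2$. A prime divisor $E$ over $Y_\infty$ lies on a smooth model. The components of its specialization are prime divisors over $X$, along which $\sigma$ and each fixed $W_j$ have the same orders as along $E$. So Lemmas \ref{basic} and \ref{ring}(3) give, for every $j\geqslant1$,
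$$
\Phi_j(E):=1-\frac{\ord_E(\sigma)}{\ell}-\frac{\ord_E(W_{j+e})}{j\ell}\geqslant\epsilon.
$$
Apply Proposition \ref{margin} with the divisor $(e+1)\Pi$. It gives $t>0$, independent of $j$ and $E$, with $\Phi_j(E)\geqslant-t\ord_E(W_{j+e})/(j\ell)$. Fix $j$ with $t(j+e)>e$ and put $N=(j+e)\ell$. Then for all $E$,
$$
1-\frac{\ord_E(\sigma^{j+e}W_{j+e})}{N}\geqslant\Big(1-\frac{e}{t(j+e)}\Big)\Phi_j(E)>0.
$$
Take a log resolution of $\Sigma$ and of the linear system $\sigma^{j+e}W_{j+e}$. By Bertini's theorem in characteristic zero, the divisor of a general member has coefficients less than $N$. It also has snc support together with the exceptional divisors and the preimage of $\Sigma$. Let $\varphi\in V_{N,F}$ restrict to the specialization of this member. The inequality $\Lambda\leqslant B$ is \eqref{small}.
\end{proof}

\subsection{Raising the multiplicity}

\begin{prop}\label{point}
We have $d=0$.
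\end{prop}

\begin{proof}
Suppose that $d\geqslant1$. Let $x'$ be a generic point of $X$ over $k(x)$. Then $Z_{a'}(x')$ is a proper closed subset cut out over $k(x')$, and $x$ is generic over $k(x')$. So there is $f\in A_{j_0,\KK}$ with $\ord_{x'}f\geqslant a'j_0$ and $f(x)\neq0$. For large $q$, some power $g_2$ of $f\sigma^{j_0}$ has level at most $\eta\ell q$ and order at least $(n+1)q$ at $x'$. It does not vanish on $G$.

Take $\varphi$ from Proposition \ref{complement} and put $l=\lfloor(1-3\eta\ell)q/N\rfloor$. Choose a $q$-admissible form $g_1$ such that $g=g_1g_2\varphi^l$ has level $q-1$. This is possible because the required level is at least $\eta\ell q$. The form $g$ is $q$-admissible. By \eqref{small} applied to $g_1g_2$,
$$
\dv(\res g)=lNB+(q-1-lN)\Lambda+T,
$$
where $T\geqslant0$ and $\deg T\leqslant4\eta q\deg P$ for large $q$. Thus $\Psi=\dv(\res g)$ satisfies \eqref{cond}, with $\gamma=1/N$ and a fixed $b\geqslant\deg\Lambda^-$.

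Fix an index $i$ for which this holds. Fix $m$ and $\Gamma$ satisfying \eqref{positive} such that $V_{m,\KK}$ realizes $\Gamma$. Suppose that $W\subset V_{m,\KK}$ realizes $\Gamma$ and that its elements vanish to order at least $\nu$ at $x'$. By Lemma \ref{lift} with $j=q$, $m'=m$ and $\Gamma'=\Gamma$, the space $\Tr(gW^q)\subset V_{m,\KK}$ realizes $\Gamma$ for large $q$. Since
$$
\mm_{x'}^{\,q(\nu+n+1)}\subset(\mm_{x'}^{\,\nu+1})^{[q]},
$$
its elements vanish to order at least $\nu+1$ at $x'$. By induction, the finite-dimensional space $V_{m,\KK}$ contains nonzero elements of arbitrarily high order at $x'$. This is impossible.
\end{proof}

\section{Bounding the volumes III: the optimal bound}\label{s:III}

By Proposition \ref{point}, $F=k$. So $\kappa$ is algebraically closed, and $Y$ is a smooth projective model of $X$ over $k$. Lemma \ref{hilbert} and Proposition \ref{level} already show that $\Vol(-K_X)$ is bounded. We now identify its value.

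\begin{prop}\label{compare}
There are an $\epsilon$-lc Fano variety $\overline{X}_\infty$ over $\kappa$ and a log resolution $Y'_\infty\to\overline{X}_\infty$ whose specializations $\overline{X}$ and $Y'$ have the following properties.
\begin{enumerate}
\item $\overline{X}=\Proj\bigoplus_mV_m$ and $\Vol(-K_X)=(-K_{\overline{X}_\infty})^n$.
\item Every prime divisor $E$ on $X$ is a divisor on $Y'$, and $a(E,\overline{X},0)\leqslant1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $B$ and $\varphi$ from Proposition \ref{complement}. After further blow-ups of $Y_\infty$, the components of $B^+$ are disjoint \cite[Proposition 2.36]{KM}. The discrepancy formula for snc pairs holds in every characteristic \cite[Corollary 2.11]{Kol}. It gives $a(E,Y,B)>1$, that is $\ord_E(\varphi)<0$, for every $E$ exceptional over $Y$. Since $\varphi\in V_N$, every prime divisor on $X$ is therefore a divisor on $Y$.

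The set of components of $\Sigma$ that are exceptional over $X$ is the same for almost all $i$. Let $\Xi$ be their sum, multiplied by a fixed positive integer larger than all coefficients of $-\Lambda$. We have $\lambda\geqslant0$ on the divisors of $X$. Hence $B+\Xi\geqslant\Lambda+\Xi\geqslant0$, and $B^-$ is supported on $\Xi$. Fix a large multiple $c$ of $N$ and put
$$
\Theta=B^++\tfrac1c(B+\Xi),\qquad\Xi'=\Xi+cB^-.
$$
Then $(Y_\infty,\Theta)$ is a klt pair, and $K_{Y_\infty}+\Theta\sim_{\mathbb{Q}}\frac1c(-K_{Y_\infty}+\Xi')$. Moreover, for all $m$,
\begin{equation}\label{sections}
V_m=H^0(Y,m(-K_Y+\Xi')).
\end{equation}
Here ``$\subset$'' holds since $\Lambda\geqslant-\Xi'$. The reverse inclusion holds since $\Xi'$ is exceptional over $X$ and every divisor of $X$ is a divisor on $Y$.

The divisor $-K_{Y_\infty}+\Xi'$ is big, because the birational system $\sigma^{2n+3}W_{2n+3}$ consists of sections of one of its multiples. By \cite[Corollary 1.1.1]{BCHM}, a klt pair of log general type in characteristic zero has a log canonical model. Let $\overline{X}_\infty$ be that of $(Y_\infty,\Theta)$. On a common log resolution, with morphisms $\rho:Y'_\infty\to Y_\infty$ and $\pi:Y'_\infty\to\overline{X}_\infty$, we have
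$$
m\rho^*(-K_{Y_\infty}+\Xi')\sim\pi^*A+Q
$$
for some $m\geqslant1$. Here $A$ is very ample, $Q$ is effective and $\pi$-exceptional, and every $\rho$-exceptional divisor is $\pi$-exceptional.

These data specialize. By \eqref{sections}, $V_{lm}=H^0(\overline{X},lA)$ for all $l$, and $Q$ is the fixed part of the system defined by $V_m$ on $Y'$. Every component of $\Xi'$ has positive coefficient in $\Lambda+\Xi'$. So its strict transform lies in $Q$ and is contracted by $\pi$. Pushing forward gives $A\sim-mK$, both on $\overline{X}_\infty$ and on $\overline{X}$.

Thus $V_{lm}=H^0(\overline{X},-lmK_{\overline{X}})$ as spaces of forms. These systems are base point free, so
$$
a(E,\overline{X},0)=1-\lambda(E)\geqslant\epsilon
$$
for every $E$. The discrepancies on $Y'_\infty$ and $Y'$ agree, so $\overline{X}_\infty$ is $\epsilon$-lc. Assertions (1) and (2) follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
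Suppose that there are $n$-dimensional $\epsilon$-lc weak log Fano pairs with $\Vol(-K_X)\notin\mathcal{V}(n,\epsilon)$ in arbitrarily large characteristics. Apply Proposition \ref{compare} to a sequence of them. The variety $\overline{X}_\infty$ and its log resolution descend to a subfield of $\kappa$ that embeds in $\mathbb{C}$. So its volume lies in $\mathcal{V}(n,\epsilon)$, a contradiction. Together with Lemma \ref{basic}, this proves the inequalities.

Conversely, for each of the finitely many elements of $\mathcal{V}(n,\epsilon)$, choose a complex $\epsilon$-lc Fano $n$-fold with that volume. Spread it out, together with a log resolution, over a finitely generated ring. Reduction at closed points gives an $\epsilon$-lc Fano $n$-fold with the same volume and a log resolution over $\overline{\mathbb{F}}_p$, for every large $p$. Base change to $k$ finishes the proof.
\end{proof}

\section{Boundedness of the underlying varieties}\label{s:IV}

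\begin{proof}[Proof of Theorem \ref{bounded}]
If the theorem fails, there is a sequence of pairs such that $p_i>i$ and $X_i$ has no very ample divisor of degree at most $i$. We reach a contradiction by showing that $X$ is the specialization of one of finitely many projective varieties over $\kappa$.

Use Proposition \ref{compare}. By \cite[Corollary 1.4.3]{BCHM} there is a $\mathbb{Q}$-factorial model $X'_\infty\to\overline{X}_\infty$ that extracts exactly those exceptional divisors on $Y'_\infty$ whose log discrepancy is at most one. Every prime divisor on $X$ is then a divisor on the specialization $X'$. Let $L$ be the strict transform on $X'$ of a general very ample divisor on $X$. Then $|L|$ has no fixed component, and
$$
X=\Proj\bigoplus_mH^0(X',mL).
$$

Specialization identifies $\Cl(X'_\infty)_{\mathbb{Q}}$ with $\Cl(X')_{\mathbb{Q}}$. Indeed, a resolution of $X'_\infty$ has $H^1(\OO)=H^2(\OO)=0$, because $\overline{X}_\infty$ is a klt Fano variety of characteristic zero. So it has $b_1=0$ and Picard number $b_2$. Its specialization has the same \'etale Betti numbers, and hence a finitely generated Picard group of rank at most $b_2$. Specialization preserves intersection numbers, so it is an isomorphism on rational Picard groups. Dividing by the classes of the exceptional divisors gives the assertion.

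The variety $X'_\infty$ is of Fano type, so it is a Mori dream space \cite[Corollary 1.3.2]{BCHM}. Thus $\Mov(X'_\infty)$ is the union of the nef cones of finitely many small $\mathbb{Q}$-factorial modifications, each generated by finitely many semi-ample classes \cite{HuK}. Each face of one of these cones defines a contraction, and the classes in its relative interior are pullbacks of ample classes. If the face lies in the boundary of $\Mov(X'_\infty)$, then the contraction has positive-dimensional general fibers or contracts a divisor. This is because the pullback of an ample class under a small birational contraction lies in the interior of the movable cone. These finitely many contractions specialize, together with the stated properties.

Suppose that $L\notin\Mov(X'_\infty)$. The segment from a fixed ample class $A$ to $L$ meets the boundary of $\Mov(X'_\infty)$ in a rational class $L_0=sA+(1-s)L$ with $0<s<1$. On $X'$, sufficiently divisible multiples of $L_0$ define an embedding outside a subset of codimension at least two. They also define the contraction of a boundary face, which is impossible.

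Hence $L\in\Mov(X'_\infty)$, and $X$ is the specialization of the target of one of the finitely many contractions.
\end{proof}

\section{Examples}

Theorem \ref{main} turns every computation of $M(n,\epsilon)$ over $\mathbb{C}$ into an optimal bound in large characteristic.

\begin{example}
Jiang, Zhang and Zou \cite{JZZ} prove that a complex canonical weak Fano threefold has degree at most $72$. So the same bound holds in characteristic greater than $p_0(3,1)$. It is attained by $\mathbb{P}(1,1,1,3)$ and $\mathbb{P}(1,1,4,6)$, whose degrees are $6^3/3$ and $12^3/24$.
\end{example}

\begin{example}
For $n\geqslant2$, Ambro's toric Fano varieties \cite[Example 6.3]{Amb} show that the exponent $2^n-n-1$ cannot be lowered over $\mathbb{C}$; see \cite[Theorem 1.1]{BDY}. The volume and the minimal log discrepancy of a toric variety depend only on its fan. So these examples exist in every characteristic, and the exponent in Corollary \ref{order} is optimal.
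\end{example}

We used large characteristic for the separability in Lemma \ref{separable}, for Proposition \ref{margin}, and for resolutions and minimal models of bounded varieties. For surfaces, no restriction on the characteristic is needed for the volume bound \cite{J}. We leave the following question open.

\begin{ques}
Can $p_0$ in Theorem \ref{bounded} be chosen independently of $\epsilon$? Does the inequality $(-(K_X+\Delta))^n\leqslant M(n,\epsilon)$ hold in every characteristic?
\end{ques}

\end{document}
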